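# Dimers on t-embeddings: Gaussian fluctuations are equivalent to maximality, with no fatness assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chelkak, Laslier and Russkikh proved that dimer height fluctuations on t-embeddings converge to the Gaussian free field (GFF). Besides two hypotheses on the dimer model, they assumed that the origami maps tend to zero and that the faces satisfy a non-degeneracy condition, Exp-Fat. We remove Exp-Fat by proving a gradient estimate that is valid on every face, however small or thin. We also replace the small-origami hypothesis by a necessary and sufficient condition: for an arbitrary Lipschitz space-like limit of the origami maps, the fluctuations are asymptotically Gaussian if and only if the limit is a maximal surface in $\mathbb R^{2,2}$.

## 1. Introduction

### Setting

We follow [CLR1]. A *t-embedding* is a tiling of a planar domain by convex polygons, coloured in chessboard fashion, whose black angles sum to $\pi$ at each interior vertex. The dimer model lives on the faces and is weighted by edge lengths. Its Kasteleyn matrix $K(b,w)\in\mathbb C$ is the common edge of $b$ and $w$, oriented counterclockwise around $w$.

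The *origami map* $\mathcal O$ folds the plane along all edges. Condition $\mathrm{Lip}(\kappa,\delta)$, where $\kappa<1$, says that
$$|\mathcal O(z)-\mathcal O(z')|\le\kappa|z-z'|\qquad\text{whenever }|z-z'|\ge\delta .$$

Let $\Omega$ be a bounded simply connected domain. Let $\mathcal T_m$ be finite t-embeddings admitting dimer covers, such that each compact subset of $\Omega$ is covered for large $m$. Assume that $\mathcal O_m\to\vartheta$ locally uniformly, where $\vartheta:\Omega\to\mathbb C$ is *space-like*, meaning locally Lipschitz with constants less than $1$. Then $\mathrm{Lip}(\kappa,\delta_m)$ holds locally for some $\kappa<1$ and $\delta_m\to0$. Conversely, that condition yields such a limit $\vartheta$ along a subsequence.

Let $\hbar_m$ be the centred height function, and put
$$H_{m,n}(v_1,\dots,v_n)=\mathbb E[\hbar_m(v_1)\cdots\hbar_m(v_n)].$$
Limits at distinct points $v_k\in\Omega$ are always taken along arbitrary vertices $v_k^{(m)}\to v_k$. Convergence in this sense is locally uniform off the diagonals. We keep two hypotheses of [CLR1], with their original labels.

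* **(II)** The functions $K_m^{-1}(w,b)$ are bounded as $m\to\infty$, uniformly on compact subsets of $(\Omega\times\Omega)\setminus\mathrm{diag}$.
* **(III)** For all $n$ and $\varepsilon,\rho>0$ there is $d>0$ such that $\limsup_m|H_{m,n}|\le\varepsilon$ whenever $\operatorname{dist}(v_n,\partial\Omega)<d$ and $v_1,\dots,v_{n-1}$ are more than $\rho$ away from each other and from $\partial\Omega$.

By the measurable Riemann mapping theorem, the metric $|dz|^2-|d\vartheta|^2$ turns $\Omega$ into a Riemann surface $\Sigma$ with quasiconformal charts. We call $\vartheta$ *maximal* if $z$ and $\vartheta$ are harmonic on $\Sigma$. By Lewy's theorem the charts are then diffeomorphisms. So maximality means that the graph of $\vartheta$ is smooth and has zero mean curvature in $\mathbb R^{2,2}$.

### Previous results

Theorem 1.4 of [CLR1] gives convergence to the GFF under (II), (III) and two further assumptions:

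* $\vartheta\equiv0$;
* *Exp-Fat*: roughly, triangles containing no disc of radius $\delta e^{-\delta'/\delta}$ form clusters of diameter at most $\delta'$, for some $\delta'\to0$.

An extension to maximal $\vartheta$ is announced there. It is carried out in [CLR2] for gradients of correlations on *perfect* t-embeddings, where a special boundary geometry replaces (II) and (III). Exp-Fat is still assumed. Chelkak and Deiman [CD] and Basok [B] extended the identification of the limit to other topologies, for holomorphic limiting kernels. Sine-Gordon limits of specific near-critical models are obtained in [BMR].

The wish to dispense with Exp-Fat is stated in [CLR1, §1.2]. Without it, [CLR1, Theorem 6.17] shows only that the gradient of a bounded harmonic function is either bounded or exponentially large. Boundedness is recorded as unknown in [BCLR, §1.5], even for Tutte embeddings. Estimates on mesoscopic scales are proved in [BCLR] and, for orthodiagonal maps, in [P]. I have seen only excerpts of the related preprint [BLR] and do not use it.

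### New results

**Theorem 1.** *In the setting above, assume (II).*

**(a)** *If (III) holds and $\vartheta$ is maximal, then for all $n$*
$$H_{m,n}(v_1,\dots,v_n)\longrightarrow\pi^{-n/2}\sum_{\text{pairings}}\ \prod_{\{i,j\}}G_\Sigma(v_i,v_j).$$
*Here $G_\Sigma$ is the Dirichlet Green function of $\Sigma$, with singularity $-\frac1{2\pi}\log|\cdot|$.*

**(b)** *Suppose that, along some subsequence, the third and fourth joint cumulants of height increments over pairwise disjoint segments tend to zero. Then $\vartheta$ is maximal.*

*Consequently, under (II) and (III), the following are equivalent:*

1. *$\vartheta$ is maximal;*
2. *the correlations converge to those of the GFF on $\Sigma$;*
3. *some subsequential limit of the correlations obeys Wick's rule for $n=3,4$.*

No assumption is made on the shapes of the faces, so (a) is new even for $\vartheta\equiv0$. I know of no earlier result of the form (b). It assumes no smoothness of $\vartheta$, and it excludes every Gaussian limit, whatever its covariance, when $\vartheta$ is not maximal. Hypotheses (II) and (III) remain assumptions, as in [CLR1].

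The discrete input is the following theorem. Its notation is recalled in §2.

**Theorem 2.** *For each $\kappa<1$ there is $C$ with the following property. Let a t-embedding cover $B(z_0,2R)$ and satisfy $\mathrm{Lip}(\kappa,\delta)$ there, with $R\ge C\delta$. Let $F$ be white-holomorphic in this disc, with primitive $I$. Then, for every $|\alpha|=1$,*
$$\sup_{B(z_0,R/2)}|F|\le \frac CR\,\operatorname*{osc}_{B(z_0,R)}\operatorname{Re}(\bar\alpha I).\tag{1}$$
*Moreover,*
$$\sup_{B(z_0,R/2)}|F|\le C\max_b|F^\bullet(b)|.\tag{2}$$
*The same holds with the colours exchanged.*

The functions $\operatorname{Re}(\bar\alpha I)$ are the harmonic functions on the associated T-graphs. Thus (1) is [CLR1, Corollary 6.18] without Exp-Fat, and [CLR1, Theorem 1.3] also holds without it. Tutte embeddings are degenerate T-graphs [CLR1, §8.1], so (1) also gives the gradient bound left open in [BCLR].

## 2. Quoted tools

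Identify $\mathbb C$ with column vectors in $\mathbb R^2$, and write $\langle\xi,\xi'\rangle=\operatorname{Re}(\xi\bar\xi')$. There are unit complex numbers $\eta_b,\eta_w$ such that $k(b,w):=\eta_b\eta_wK(b,w)$ is real and
$$d\mathcal O=\eta_w^2\,dz\ \text{ on } w,\qquad d\mathcal O=\bar\eta_b^2\,d\bar z\ \text{ on } b.$$
Under $\mathrm{Lip}(\kappa,\delta)$, faces have diameter at most $\delta$. Fix a triangulation of every face by diagonals.

**(T1) t-holomorphic functions** [CLR1, Lemmas 3.4 and 3.8, Proposition 5.4]. A *white-holomorphic* function is given by values $F^\bullet(b)\in\eta_b\mathbb R$ with $\sum_bF^\bullet(b)K(b,w)=0$ at each white face of the region.

There are unique complex values $F$ on white triangles for which the following form is closed: it equals $2F^\bullet dz$ on black faces and $F\,dz+\bar F\,d\bar{\mathcal O}$ on white triangles. The values in $w$ depend real-linearly on the $F^\bullet(b)$ with $b$ adjacent to $w$.

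On each black face, define $F$ to be its value on a fixed adjacent white triangle. Then $\langle F,\eta_b\rangle\eta_b=F^\bullet(b)$ on $b$ and on all adjacent white triangles, and the closed form is everywhere
$$dI=F\,dz+\bar F\,d\bar{\mathcal O}.$$
*Black-holomorphic* functions $G$ are defined symmetrically, with values $G^\circ(w)\in\eta_w\mathbb R$ and closed form $G\,dz+\bar G\,d\mathcal O$. Constants are holomorphic in both senses.

**(T2) T-graphs** [CLR1, Propositions 4.3 and 4.15, §5, §6.1]. For generic unit $\alpha$, the map $\Phi=z+\alpha^2\mathcal O$ sends the white faces, by similarities, to polygons forming a tiling. It sends each black face to a segment. Every vertex lies in the relative interior of exactly one of these segments.

The functions $h$ defined by $h\circ\Phi=\operatorname{Re}(\bar\alpha I)$ are locally exactly the continuous functions that are affine on each segment and on the image of each white triangle. On such an image, $dh=\operatorname{Re}(\bar\alpha F\,d\Phi)$.

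For every unit $\alpha$, condition $\mathrm{Lip}(\kappa,\delta)$ gives
$$\Phi(B(z,r))\supset B(\Phi(z),(1-\kappa)r),\qquad r\ge\delta.\tag{3}$$

**(T3) Harnack and Hölder estimates** [CLR1, Propositions 4.17, 5.7, 6.9 and 6.13, Corollary 6.12]. These require only $\mathrm{Lip}(\kappa,\delta)$. There are $L,\gamma>0$, depending on $\kappa$, such that the following hold for $F$ white-holomorphic in $B(z,2r)$ with $r\ge L^2\delta$.

* If $g=\operatorname{Re}(\bar\alpha F)$ or $g=\operatorname{Re}(\bar\alpha I)$ is nonnegative, then $\sup g\le L\inf g$ on $B(z,r/L)$.
* For $L\delta\le\rho\le r$, we have $\operatorname{osc}_{B(z,\rho)}F\le L(\rho/r)^\gamma\operatorname{osc}_{B(z,r)}F$.

**(T4) The Tutte–Floater theorem** [F]. Consider a piecewise linear map of a triangulated polygon. Suppose it sends each interior vertex to a convex combination, with positive weights, of the images of its neighbours. Suppose it sends the boundary vertices, in counterclockwise order, to the vertices of a strictly convex polygon. Then it is an orientation-preserving homeomorphism onto that polygon.

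**(T5) Quasiregular maps** [AIM, Chapters 3 and 5]. A nonconstant quasiregular map is a holomorphic function composed with a quasiconformal homeomorphism. In particular, it obeys the argument principle, and its Jacobian is positive almost everywhere. Uniformly bounded maps with a common distortion bound are locally equicontinuous. Quasiconformal maps are locally Hölder and locally quasisymmetric, and they preserve null sets and $W^{1,2}_{\rm loc}$.

## 3. Proof of Theorem 2

The idea is that, on a fixed face, the gradients of harmonic measures in a square form a convex polygon. Harnack's inequality confines this polygon to a cross, and convexity then confines it to a strip. Deducing the sign of a Jacobian from convex boundary data is the classical idea of Radó, Kneser and Choquet.

By continuity we may take $\alpha$ generic. Fix a white triangle $u$ meeting $B(z_0,R/2+\delta)$ and a point $z_1$ inside $u$. Translate so that $\Phi(z_1)=0$. Put $\Delta=\Phi(u)$ and $r=(1-\kappa)R/10$.

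Let $Q$ be a square of side $2r$, of any orientation, centred within $r/10$ of $0$. By (3), $Q\subset\Phi(B(z_1,R/5))$. Choose the centre so that $\partial Q$ contains no vertex and no corner of $Q$ lies on a side of a triangle. Use coordinates $x_1,x_2$ parallel to the sides of $Q$.

**Step 1: a Dirichlet problem.** Mark the T-graph vertices in $Q$, the corners of $Q$, and the points where sides of triangles cross $\partial Q$. Refine the tiling of $Q$ to a triangulation with exactly these vertices.

Call a piecewise linear function *harmonic* if it is affine on every $\Phi(b)\cap Q$. Equivalently, its value at each interior vertex is the linear interpolation of its values at the two neighbouring vertices of the segment through it. Such a function is affine on each original triangle contained in $Q$, because it is affine on the three sides. So (T2) and (T3) apply to it in $B(z_1,r/4)$.

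The associated Markov chain reaches the boundary almost surely. Otherwise there would be a closed class of interior vertices, and an extreme point of that class would lie strictly between two of its members. Hence the Dirichlet problem is uniquely solvable, and its solution is continuous in the weights and the boundary data.

Perturbing the weights and boundary data, and applying (T4), we obtain:

> $(*)$ Let $g_1,g_2$ be harmonic. If the boundary values of $(g_1,g_2)$ go once counterclockwise around the boundary of a convex polygon, with repetitions allowed, then $\det(\nabla g_1,\nabla g_2)\ge0$ throughout $Q$.

List the boundary vertices counterclockwise as $a_1,\dots,a_N=a_0$, with $a_0$ a corner. Let $\omega_j$ be the harmonic function with boundary values $\mathbf 1_{a_j}$. To the boundary edge $e_j=[a_j,a_{j+1}]$ attach the point
$$P_j=(P_j^1,P_j^2)=\nabla(\omega_1+\dots+\omega_j)|_\Delta,\qquad P_0=P_N=0.$$
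Every harmonic $g$ satisfies
$$\nabla g|_\Delta=\sum_jg(a_j)(P_j-P_{j-1}).\tag{4}$$
The chain cannot reach a corner, so $P_{j-1}=P_j$ whenever $a_j$ is a corner.

**Step 2: convexity.** Write $[ijk]=\det(P_j-P_i,P_k-P_j)$. Apply $(*)$ to the harmonic measures of two consecutive boundary arcs. Their boundary values are $(1,0)$, $(0,1)$, $(0,0)$ in this order. Therefore
$$[ijk]\ge0\qquad\text{for cyclically ordered }i,j,k.\tag{5}$$
The points $P_j$ are not collinear, by (4) applied to linear $g$.

We claim that no affine function $\ell$ has strictly alternating signs at four cyclically ordered points $P_i,P_j,P_k,P_l$. Indeed, the identity
$$[jkl]\,\ell(P_i)-[ikl]\,\ell(P_j)+[ijl]\,\ell(P_k)-[ijk]\,\ell(P_l)=0$$
and (5) would force the four points onto a line. Take $P_n$ off that line, and relabel cyclically so that $n,i,j,k$ are in order. The vectors $P_j-P_i$ and $P_k-P_j$ point in opposite directions. So $[nij]$ and $[njk]$ have opposite signs, contradicting (5).

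Thus almost every level of a coordinate is crossed at most twice, and
$$\sum_j|P_j^\nu-P_{j-1}^\nu|\le4\max_j|P_j^\nu|,\qquad\nu=1,2.\tag{6}$$

**Step 3: the cross.** Let $e_i$ lie on the right side of $Q$ and $e_j$ on the left side. Let $\omega=\omega_{i+1}+\dots+\omega_j$, with cyclic indices; this is the harmonic measure of an arc containing the top side.

The boundary values of $(x_1,\omega)$ go once counterclockwise around a rectangle. By $(*)$, $\partial_2\omega\ge0$ throughout $Q$.

By (T2), $\partial_2\omega$ is a projection of a white-holomorphic function onto a fixed direction. By (T3) and (3), its values on all triangles meeting $B(0,cr)$ are comparable, where $c=c(\kappa)>0$. Its integral along a generic vertical chord of that disc is at most $1$, since $0\le\omega\le1$. Hence
$$0\le P_j^2-P_i^2=\partial_2\omega|_\Delta\le A:=C(\kappa)/r.$$

It follows that the numbers $P_j^2$, for $e_j$ vertical, all lie in an interval of length $A$. This interval contains $0$, because $P_{-1}=P_0=0$ and one of $e_{-1},e_0$ is vertical. So $|P_j^2|\le A$ for vertical $e_j$. Likewise $|P_j^1|\le A$ for horizontal $e_j$.

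Corners contribute no increment. The closed polygonal line $P_0P_1\cdots P_N$ therefore lies in the cross
$$\{|x_1|\le A\}\cup\{|x_2|\le A\}.$$

**Step 4: the strip.** Suppose that $|P_i^1|>3A$ and $|P_k^2|>3A$ for some $i,k$. The line through $P_i$ and $P_k$ then misses the central square $[-A,A]^2$. To see this, take both large coordinates positive. The segment $[P_i,P_k]$ lies in $\{x_1+x_2>2A\}$, and its two extensions lie in $\{x_1>3A\}$ and $\{x_2>3A\}$.

Both polygonal arcs joining $P_i$ to $P_k$ meet the central square, since they join different arms of the cross. By (5), however, they lie in opposite closed half-planes bounded by the line. This is a contradiction.

So $\max_j|P_j^\nu|\le3A$ for at least one $\nu$. By (4) and (6), the function $h$ of (T2) satisfies
$$\big|\partial_\nu h|_\Delta\big|\le6A\operatorname{osc}_Qh$$
in one of the two directions parallel to the sides of $Q$.

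Apply this also to a square rotated by $\pi/4$. We obtain bounds in two directions at angle $\pi/4$ or $3\pi/4$. They bound $|\nabla h|=|F|$ on $\Delta$, which proves (1).

**Step 5: proof of (2).** Let $M=\max|F^\bullet|$. The slope of $h$ along each segment is at most $M$. Fix a vertex $v_0$ of $\Delta$. Both
$$(h-h(v_0))^2\qquad\text{and}\qquad M^2|\cdot-v_0|^2-(h-h(v_0))^2$$
are convex along segments, and hence subharmonic for the chain.

Let $g$ be harmonic in $Q$ with boundary values $(h-h(v_0))^2$. The first subharmonicity gives $g\ge(h-h(v_0))^2$. The second gives $g(v_0)\le M^2(\operatorname{diam}Q)^2$.

By (T3), $\operatorname{Re}(\bar\alpha I)$ has oscillation at most $CMR$ on $B(z_1,c'R)$, for some $c'=c'(\kappa)>0$. Applying (1) in this smaller disc proves (2). The statement for the other colour is symmetric. ∎

## 4. The limiting kernel

From now on we assume (II). This section adapts [CLR1, §3.3 and §7], with Theorem 2 in place of Exp-Fat.

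Define a function $X_m$ with values in real $2\times2$ matrices by
$$\xi^TX_m\xi'=\tfrac12\operatorname{Re}\big(\xi\xi'z+\xi\bar\xi'\mathcal O_m\big),$$
and define $X$ likewise from $\vartheta$. The increment of $X_m$ along the edge $K(b,w)$ is
$$k(b,w)\,\eta_b\eta_w^T.\tag{7}$$

Let $F$ be white-holomorphic and $G$ black-holomorphic. The forms $F^TdX_m$ and $dX_m\,G$ are closed by (T1). So is $F^TdX_m\,G$: its tangential components match across diagonals by these two facts, and across edges by (7).

By (T1), there are locally supported vectors $\lambda_y(b),\lambda'_x(w)\in\mathbb R^2$ with
$$F(y)=\sum_b\lambda_y(b)\langle F^\bullet(b),\eta_b\rangle,\qquad G(x)=\sum_w\lambda'_x(w)\langle G^\circ(w),\eta_w\rangle.$$
Set
$$S_m(x,y)=\sum_{w,b}\lambda'_x(w)\,k^{-1}(w,b)\,\lambda_y(b)^T.$$
Outside an $O(\delta_m)$-neighbourhood of the diagonal, its rows are white-holomorphic in $y$ and its columns are black-holomorphic in $x$. For $x\in w$,
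$$\eta_w^TS_m(x,y)=F_w(y)^T,\qquad\text{where }F_w^\bullet(b)=\bar\eta_wK^{-1}(w,b).$$
In particular, $\eta_w^TS_m(x,y)\eta_b=k^{-1}(w,b)$ for $x\in w$ and $y\in b$.

By (II) and (2), the functions $F_w$ are locally uniformly bounded off the diagonal. Applying (2) again, in the variable $x$, bounds $S_m$. By (T3) and Arzelà–Ascoli, every subsequence has a further subsequence along which $S_m\to S$ locally uniformly off the diagonal, with $S$ continuous. Fix such a subsequence.

On every piecewise smooth path, $dX_m\to dX$ weak-$*$ in $L^\infty$. Hence $S(x,y)\,dX(y)$ is closed in $y\ne x$, and $dX(x)\,S(x,y)$ is closed in $x\ne y$. Their counterclockwise periods around the pole are
$$\oint S(x,y)\,dX(y)=\mathrm{Id},\qquad\oint dX(x)\,S(x,y)=-\mathrm{Id}.\tag{8}$$

To prove the first identity, note that (7) gives $\oint F_w^TdX_m=\eta_w^T$. So the columns of $\oint S_m\,dX_m-\mathrm{Id}$ are black-holomorphic functions of $x$ with $G^\circ=0$, and they vanish. The second identity is symmetric. Its sign arises because edges run clockwise around black faces.

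**Cumulants.** We use Kenyon's method [K]. By the determinantal formula, the joint cumulant of the indicators of $n$ distinct edges $b_iw_i$ is
$$(-1)^{n-1}\sum_{\sigma}\prod_ik(b_i,w_i)\,k^{-1}(w_i,b_{\sigma(i)}),$$
where $\sigma$ runs over the $n$-cycles.

Take disjoint paths $\gamma_i$ from $\tilde v_i$ to $v_i$, and sum over edges of nearby lattice paths using (7). By closedness in each variable, we may move the lattice paths onto the $\gamma_i$, up to end segments whose length tends to zero. The joint cumulant of the increments $\hbar_m(v_i)-\hbar_m(\tilde v_i)$ therefore converges to
$$(-1)^{n-1}\int_{\gamma_1}\!\!\cdots\!\int_{\gamma_n}\sum_\sigma\operatorname{tr}\big[dX(x_1)S(x_1,x_{\sigma(1)})\,dX(x_{\sigma(1)})\cdots S(x_{\sigma^{-1}(1)},x_1)\big].\tag{9}$$

**A scalar kernel.** Let $\theta=dz+\mu\,d\bar z$, with $|\mu|<1$, be the $(1,0)$-form of $\Sigma$. Write $dX=N\theta+\bar N\bar\theta$. The quadratic form $\det dX=-\frac14(|dz|^2-|d\vartheta|^2)$ is a multiple of $|\theta|^2$, so $\det N=0$. Thus, almost everywhere,
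$$dX=p\,q^T\theta+\bar p\,\bar q^T\bar\theta,\qquad p,q\in\mathbb C^2.$$

Since $\det dX=\det(p,\bar p)\det(q,\bar q)|\theta|^2$, both $(p,\bar p)$ and $(q,\bar q)$ are bases. Normalise $p_1=1$. Then $p$ and $q$ are continuous functions of the matrix $D\vartheta$, which ranges in the open unit ball for the operator norm. At $D\vartheta=0$ both are proportional to $(1,i)$. By connectedness,
$$\operatorname{Im}(p_2/p_1)>0,\qquad\operatorname{Im}(q_2/q_1)>0.\tag{10}$$
Locally in $\Omega$, the vectors $p,q$ stay in compact sets on which (10) holds.

For $U\subset\Omega$ put $U^\pm=U\times\{\pm\}$ and $\hat U=U^+\cup U^-$. Use $(p,q,\theta)$ on $\Omega^+$ and their conjugates on $\Omega^-$. For $x,y\in\hat\Omega$ define
$$s(x,y)=q(x)^TS(x,y)\,p(y).$$
The integrand in (9) is the sum, over all choices of sheets, of $c_n\,\theta(x_1)\cdots\theta(x_n)$, where
$$c_n(x_1,\dots,x_n)=\sum_{n\text{-cycles }\sigma}\ \prod_is(x_i,x_{\sigma(i)}).\tag{11}$$

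## 5. The kernel near the diagonal

Fix $x\in\Omega$. For $\xi\ne0$ put $f_\xi=S(x,\cdot)^T\xi$, and let $I_\xi$ be a primitive of $f_\xi\,dz+\bar f_\xi\,d\bar\vartheta$. By (8), its period around $x$ is $2\bar\xi$.

**Lemma 3.**

*(i) For each $x$ and $\xi$ there is $\varepsilon>0$ such that the oscillation of $I_\xi$ on $B(y,\varepsilon|y-x|)$ stays bounded as $y\to x$.*

*(ii) Every point of $\Omega$ lies in a disc $U$ such that $s\ne0$ almost everywhere on $U^+\times U^+$ and on $U^-\times U^-$.*

*Proof.* Work in a disc $B\Subset\Omega$ near which $\vartheta$ is $\kappa$-Lipschitz and $\mathrm{Lip}(\kappa,\delta_m)$ holds. Put
$$E_\xi=\exp(\pi iI_\xi/\bar\xi).$$
This function is single-valued and nonvanishing on $B\setminus\{x\}$, and it winds once around $0$ along circles about $x$. It is quasiregular with distortion at most $(1+\kappa)/(1-\kappa)$.

**Special directions.** First let $\xi$ be a subsequential limit of $\eta_{w_m}$, where $w_m\to x$. We show that $E_\xi$ is bounded near $x$. This is a version of the one-sided maximum principle used in [CLR1, Proposition 7.1].

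Let $I_m$ be the primitive of $F_{w_m}$ outside $w_m$, and put $E_m=\exp(\pi i\eta_{w_m}I_m)$. After normalisation, $E_m\to E_\xi$ locally uniformly off $x$. The Jacobian of $I_m$ is $4|F_{w_m}^\bullet|^2$ on black faces and $0$ on white faces. So the Jacobian of $E_m$ is nonnegative.

Along $\partial w_m$, the increments of $\eta_{w_m}I_m$ are real and sum to $2$. Hence $E_m(\partial w_m)$ lies on a circle, and its winding number about any point off that circle is $0$ or $1$. By degree theory, for every fixed circle $\gamma$ about $x$, all winding numbers of $E_m\circ\gamma$ are nonnegative. The same follows for $E_\xi\circ\gamma$.

If $|c|>\max_{\partial B}|E_\xi|$, then $E_\xi\circ\partial B$ has winding number zero about $c$. Apply the argument principle between $\partial B$ and arbitrarily small circles $\gamma$. It shows that $E_\xi$ omits $c$, so $E_\xi$ is bounded.

By (T5), the singularity at $x$ is removable. The winding number shows that $x$ is a simple zero, so $E_\xi$ is quasiconformal near $x$. Quasisymmetry gives $\varepsilon>0$ such that
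$$|E_\xi(y')-E_\xi(y)|\le\tfrac12|E_\xi(y)|\qquad\text{for }|y'-y|\le\varepsilon|y-x|$$
and $y$ near $x$. This proves (i) for these $\xi$.

**All directions.** For any unit $\xi$, the map $z-\bar\xi^2\mathcal O_m$ has Jacobian $|\xi^2-\eta_w^2|^2$ on white faces and $0$ on black faces. Comparing areas in (3), we find a white face within $\delta_m$ of $x$ with $|\xi^2-\eta_w^2|\ge1-\kappa$. So there are two linearly independent special directions. Since $dI_\xi$ is real-linear in $\xi$, (i) holds for all $\xi$.

Chaining the discs in (i) gives $\big|\log|E_\xi(y)|\big|\le C\log(1/|y-x|)$ near $x$. The holomorphic factor of $E_\xi$ in (T5) therefore has at most a pole. By the winding number, it has a simple zero at $x$, for every $\xi\ne0$.

**Uniform injectivity.** Let $x$ range over the concentric disc of half the radius of $B$, and let $|\xi|=1$. Normalise $E_\xi=1$ at a fixed point of $\partial B$. By continuity of $S$, we have $M^{-1}\le|E_\xi|\le M$ on $\partial B$, with $M$ independent of $x$ and $\xi$.

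By the argument principle, each value of modulus less than $1/M$ is taken exactly once in $B$. The maps $E_\xi$ are locally equicontinuous and vanish at $x$. So there is a disc $U$, concentric with $B$, on which $E_\xi$ is injective for all $x\in U$ and all $\xi$. Consequently $I_\xi$ is injective on the universal cover of $U\setminus\{x\}$.

**The sign of $\det S$.** For distinct points $y,y'$ of that cover, the real-linear map
$$J_{y,y'}:\xi\mapsto I_\xi(y')-I_\xi(y)$$
is thus invertible. The sign of its determinant is constant, because the space of such pairs is connected.

Fix $y$ and take $y'$ close to $x$. Then $|E_\xi(y')|<|E_\xi(y)|$ for all unit $\xi$, that is, $\operatorname{Im}(J_{y,y'}(\xi)/\bar\xi)>0$. The straight homotopy from $J_{y,y'}$ to $\xi\mapsto i\bar\xi$ consists of invertible maps. Hence $\det J_{y,y'}<0$ for all pairs.

Now let $y'\to y$, and put
$$\mathcal L(c)=c\,(y'-y)+\bar c\,\overline{(\vartheta(y')-\vartheta(y))}.$$
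We have $\det\mathcal L>0$, and $\mathcal L^{-1}J_{y,y'}\to S(x,y)^T$ by continuity of $S$. Therefore $\det S(x,y)\le0$ for distinct $x,y\in U$. Also $S(x,y)\ne0$ for almost every $y$, because the Jacobian of $I_\xi$ is positive almost everywhere.

If $\det S<0$, then (10) shows that $(Sp)_2/(Sp)_1$ lies in the lower half-plane, while $-q_1/q_2$ lies in the upper half-plane. So $q^TSp\ne0$. If $S$ has rank one, write $S=ac^T$ with real nonzero vectors $a,c$. Then $q^TSp=(q^Ta)(c^Tp)\ne0$ by (10). This proves (ii) on $U^+$, and conjugation gives it on $U^-$. ∎

## 6. Proof of Theorem 1(a)

The surface $\Sigma$ is simply connected and carries the bounded nonconstant harmonic function $z$. So there is a conformal map $\zeta$ from $\Sigma$ onto the upper half-plane. In this section take $\theta=d\zeta$, rescaling $q$ accordingly. Then $pq^T=\partial_\zeta X$ is holomorphic, and so are $p$ and $q$. Identify $\hat\Omega$ with $\mathbb C\setminus\mathbb R$ through $t=\zeta$ on $\Omega^+$ and $t=\bar\zeta$ on $\Omega^-$.

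**The kernel.** For $x\in\hat\Omega$, the form
$$q(x)^TS(x,y)\,dX(y)=s(x,y^+)\,q^Td\zeta+s(x,y^-)\,\bar q^Td\bar\zeta$$
is closed. Since $q$ and $\bar q$ are independent, $s(t,t')$ is holomorphic in $t'\ne t,\bar t$. In the same way it is holomorphic in $t$.

In particular, $I_\xi$ is locally harmonic. Lemma 3(i) and the classical gradient estimate show that $s(t,\cdot)$ has at most simple poles at $t$ and $\bar t$. By (8), the period of the form above is $q(x)^T$, which determines both residues:
$$s(t,t')=\frac{\operatorname{sign}\operatorname{Im}t}{2\pi i\,(t'-t)}+s_0(t,t'),$$
where $s_0(t,\cdot)$ has no singularity. By Cauchy's formula, $s_0$ is jointly holomorphic on $(\mathbb C\setminus\mathbb R)^2$.

It follows that $c_2-\frac1{4\pi^2(t_1-t_2)^2}$ is holomorphic; there is no simple pole, by symmetry. The double pole in (9) is exactly that of $\pi^{-1}d_{v_1}d_{v_2}G_\Sigma$.

For $n\ge3$, the function $c_n$ has at most a simple pole along each hyperplane $t_i=t_j$. Exchanging $i$ and $j$ pairs the cycles containing $i\to j$ with those containing $j\to i$, and their residues cancel. So $c_n$ is holomorphic on $(\mathbb C\setminus\mathbb R)^n$. For $n=3$, this cancellation appears in [CLR1, §7.2].

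**Existence of limits.** Let $D_j$ denote the difference between the values at $v_j$ and at $\tilde v_j$ in the $j$th variable, all points being distinct. By (9), $D_1\cdots D_nH_{m,n}$ converges.

Suppose that $D_1\cdots D_kH_{m,n}$ always converges. By (III), taking $\tilde v_k$ near $\partial\Omega$ makes
$$\limsup_m\big|D_1\cdots D_kH_{m,n}-D_1\cdots D_{k-1}H_{m,n}\big|$$
arbitrarily small. So $D_1\cdots D_{k-1}H_{m,n}$ converges as well. By induction, $H_{m,n}$ converges.

By (III), the limit tends to zero when one point tends to $\partial\Omega$ and the others stay fixed. The limiting joint cumulants $\Gamma_n$ of the heights inherit this property.

**Identification.** Put $r_2=\Gamma_2-\pi^{-1}G_\Sigma$, and $r_n=\Gamma_n$ for $n\ge3$. We have shown that $D_1\cdots D_nr_n$ is a sum of integrals of forms that are holomorphic in $t_1,\dots,t_n$ and have no singularities.

Hence $v_n\mapsto D_1\cdots D_{n-1}r_n$ extends to a harmonic function on $\Sigma$. It tends to zero at $\partial\Omega$, so it vanishes. Sending $\tilde v_{n-1},\dots,\tilde v_1$ to $\partial\Omega$ in turn gives $r_n=0$.

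These are the cumulants of the stated GFF. They do not depend on the subsequence, so the whole sequence converges. ∎

## 7. Proof of Theorem 1(b)

Here $p$ and $q$ are only measurable. We begin with a criterion for maximality.

**Lemma 4.** *Let $V\subset\Omega$ be open and connected. Let $g$ be a locally bounded measurable function on $V$ that is not almost everywhere zero. If $g\,q\,\theta$ or $g\,p\,\theta$ is closed, then $X$ is harmonic on $V\subset\Sigma$.*

*Proof.* Consider the first case; the second follows by transposition. In a conformal chart $\zeta$, write $gq\theta=Y\,d\zeta$. This is a closed $L^2_{\rm loc}$ form, so $Y$ is holomorphic by Weyl's lemma. Its zeros are isolated.

Away from these zeros, $Y$ and $\bar Y$ are independent, by the local uniformity in (10). There we have
$$dX=Z\,Y^Td\zeta+\bar Z\,\bar Y^Td\bar\zeta,\qquad Z\in L^2_{\rm loc}.$$
Closedness of $dX$ gives $(\bar\partial Z)Y^T=(\partial\bar Z)\bar Y^T$ in the sense of distributions. Hence $\bar\partial Z=0$, and $X$ is harmonic there. Isolated points are removable because $X$ is continuous. ∎

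Choose the subsequence of §4 inside the one given in (b). Apply (9) to segments parallel to the axes. Fubini's theorem and Lebesgue differentiation give
$$c_3=0,\qquad c_4=0\qquad\text{almost everywhere}.$$
Let $U$ be a disc as in Lemma 3(ii). Suppose, for a contradiction, that $X$ is not harmonic in $U$.

**Step 1: $s$ is a Cauchy kernel.** All identities in this step hold almost everywhere. Choose $o\in U^+$ so that $c_3(o,\cdot,\cdot)$ and $c_4(o,\cdot,\cdot,\cdot)$ vanish, and $s(o,x)s(x,o)\ne0$ on $U^+$. On the set of points where $s(o,x)s(x,o)\neq0$, define
$$\tilde s(x,y)=\frac{s(x,y)}{s(x,o)\,s(o,y)}.$$
By (11), the two identities at $o$ become
$$\tilde s(x,y)=-\tilde s(y,x),\tag{12}$$
$$\tilde s(x,x')\tilde s(x',y)+\tilde s(x',y)\tilde s(y,x)+\tilde s(y,x)\tilde s(x,x')=0.\tag{13}$$

We show that $\tilde s$ is defined and nonzero almost everywhere on $\hat U\times\hat U$. Take a typical $y\in U^-$, and for $x\in U^+$ put
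$$a(x)=\frac{s(x,y)}{s(x,o)},\qquad b(x)=\frac{s(y,x)}{s(o,x)}.$$

Neither function vanishes almost everywhere. Indeed, if $b=0$, the closed form $q(y)^TS(y,\cdot)\,dX$ is a scalar multiple of $\bar q^T\bar\theta$ on the punctured disc. It is nonzero by (8). Lemma 4, applied to its conjugate, would make $X$ harmonic on the punctured disc and hence on $U$. If $a=0$, use $dX\,S(\cdot,y)\,p(y)$ in the same way.

By (12), the identity $c_3(y,x,x')=0$ for $x,x'\in U^+$ gives $b(x)a(x')=b(x')a(x)$. So $b=\lambda a$ with $\lambda\ne0$. Then $c_3(o,x,y)=0$ gives
$$s(y,o)=-\lambda s(o,y).$$
If both sides vanished, only two cycles would survive in $c_4(o,x,x',y)=0$. They would give $2\lambda a(x)a(x')=0$, which is impossible.

Thus $s(o,y)s(y,o)\ne0$, and (12) and (13) hold on all of $\hat U$. If $\tilde s(y,x)=0$ for a typical pair $y\in U^-$, $x\in U^+$, then (13) forces $a=0$. So $\tilde s\ne0$ almost everywhere.

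Dividing (13) by the product of its three factors gives
$$\frac1{\tilde s(x,x')}+\frac1{\tilde s(x',y)}+\frac1{\tilde s(y,x)}=0.$$
Together with (12), this shows that $1/\tilde s(x,y)=t(x)-t(y)$ for a measurable function $t:\hat U\to\mathbb C$. Therefore
$$s(x,y)=\frac{\varphi(x)\,\psi(y)}{t(x)-t(y)},\tag{14}$$
where $\varphi=s(\cdot,o)$ and $\psi=s(o,\cdot)$ are nonzero almost everywhere. Since $t(x)\ne t(y)$ almost everywhere, every level set of $t$ is null.

**Step 2: continuity.** Define affine functions of $\tau\in\mathbb C$ by
$$\ell_y(\tau)=\frac{\tau-t(y)}{\psi(y)}.$$
Let $U_0\subset U$ be a set of full measure such that, for $y\in U_0$, (14) holds at both $y^+$ and $y^-$ for almost every $x$.

Fix an arbitrary $y_0\in U$. We claim that, as $y\to y_0$ in $U_0$, the functions $\ell_{y^\pm}$ converge to linearly independent affine functions $\ell_\pm$.

For $v\in\mathbb C^2$, define a function on $\hat U$ by
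$$\Lambda v(x)=\varphi(x)^{-1}q(x)^TS(x,y_0)\,v.$$
The linear map $\Lambda$ is injective. Indeed, if $\Lambda v=0$ almost everywhere on both sheets, then $S(\cdot,y_0)v=0$ on $U\setminus\{y_0\}$ by continuity. Then (8) gives $v=0$.

Let $y_k\to y_0$ in $U_0$, and pass to a subsequence along which $p(y_k)\to p_*$. By (14) and continuity of $S$,
$$1/\ell_{y_k^+}(t(x))\longrightarrow\Lambda p_*(x)\qquad\text{for almost every }x.$$
The limit is nonzero on a set of positive measure, and $t$ takes at least two values on that set. So $\ell_{y_k^+}$ converges to a nonzero affine function $\ell_+$, and $\Lambda p_*=1/\ell_+(t)$. Similarly $\ell_{y_k^-}\to\ell_-$ and $\Lambda\bar p_*=1/\ell_-(t)$. By injectivity of $\Lambda$, the functions $\ell_\pm$ are independent.

Any other subsequential limit $p_*'=c_+p_*+c_-\bar p_*$ satisfies $c_+/\ell_++c_-/\ell_-=1/\ell$ for some affine $\ell$. That is,
$$\ell\cdot(c_+\ell_-+c_-\ell_+)=\ell_+\ell_-.$$
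Unique factorisation of binary quadratic forms gives $c_+c_-=0$. By (10) and the normalisation $p_1=1$, we get $p_*'=p_*$. So $p_*$ and $\ell_\pm$ do not depend on the subsequence, which proves the claim.

**Step 3: separating the two sheets.** Let $t_\pm$ be the zeros of $\ell_\pm$ on the Riemann sphere, with the convention that a constant has its zero at $\infty$. They are distinct. Assume that $t_+$ is finite; otherwise use $t_-$ and conjugate at the end.

Choose small disjoint closed discs $\mathcal D_\pm$ around $t_\pm$, and then a small disc $V\ni y_0$, so that:

* for $y\in V\cap U_0$, we have $t(y^\pm)\in\mathcal D_\pm$, the functions $|\ell_{y^\pm}|$ are uniformly bounded below outside $\mathcal D_\pm$, and $\psi(y^+)$ is bounded;
* $t(x)\notin\mathcal D_+\cup\mathcal D_-$ for a set of $x\in\hat U\setminus\hat V$ of positive measure.

The first requirement can be met by Step 2. The second can be met because the level sets of $t$ are null.

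On $V$ consider the bounded forms
$$\Theta_\tau=\frac{q^T\theta}{\ell_{y^+}(\tau)}+\frac{\bar q^T\bar\theta}{\ell_{y^-}(\tau)}.$$
They depend holomorphically on $\tau$ in the connected open set $\mathbb C\setminus(\mathcal D_+\cup\mathcal D_-)$.

For $\tau=t(x)$ with typical $x\notin\hat V$, formula (14) gives
$$\Theta_\tau=\varphi(x)^{-1}q(x)^TS(x,\cdot)\,dX,$$
which is closed on $V$. This happens for uncountably many $\tau$. Pairing $d\Theta_\tau$ with test functions and applying the identity theorem, we see that every $\Theta_\tau$ is closed.

Integrate in $\tau$ over a circle that encloses $\mathcal D_+$ and not $\mathcal D_-$. The result is the closed form
$$2\pi i\,\psi(y^+)\,q^T\theta .$$
By Lemma 4, $X$ is harmonic in $V$. Since $y_0$ was arbitrary, $X$ is harmonic in $U$, contrary to our assumption.

So $X$ is harmonic in each such disc $U$. These discs cover $\Omega$, and therefore $\vartheta$ is maximal. ∎

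Finally, Wick's rule for $n=3,4$ says that the third and fourth cumulants of the heights vanish. Those of the increments then vanish too. So parts (a) and (b) give the equivalence stated in Theorem 1.
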